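\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=2.2cm,bottom=2.2cm,right=2cm,left=2cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\QG}{\mathsf{QG}}
\DeclareMathOperator*{\avg}{avg}
\title{The generalized Hadwiger-Nelson problem\\ for connected quadratic graphs}
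\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be a non-degenerate quadratic form in $n\ge2$ variables over an infinite field $F$ of characteristic different from $2$, and join $v,w\in F^n$ when $Q(v-w)=1$. We prove that if this graph is connected, then its chromatic number has only two possible values. It equals the chromatic number of Euclidean space $\RR^n$ if $Q$ is positive definite for some ordering of $F$, and it is infinite otherwise. No regularity is imposed on the colorings. A weaker connectivity assumption suffices, and the theorem therefore applies to sums of five or more squares over every field of characteristic zero. The proof rests on a rigidity theorem for rotation-invariant measures that holds over arbitrary fields. As an application, we show that the ordinary chromatic number of the plane $\QQ_p^2$ tends to infinity with $p$. This gives a strong negative answer to a question of Bardestani and Mallahi-Karai.
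\end{abstract}

%=====================================
\section{Introduction}

Write $\chi(\RR^n)$ for the least number of colors in a coloring of $\RR^n$ in which points at distance one receive different colors. Finding this number is the Hadwiger-Nelson problem. For a long time the best lower bounds were available only for measurable colorings: the bound $\chi(\RR^2)\ge5$ was proved by Falconer~\cite{Falconer} in the measurable setting in 1981, and by de Grey~\cite{deGrey} in general in 2018. This gap was closed in 2026. Arbitrary colorings of $\RR^n$ can be replaced by measurable ones, by work of OpenAI~\cite{OAI} for $n=2$, of Koshelev, Kupavskii and Voronov~\cite{KKV} for $n=3$, and of Davies~\cite{Davies} for $n\ge4$. The first of these papers deduces that $\chi(\RR^2)\ge6$, and the last also shows that $\chi(\QQ^n)=\chi(\RR^n)$ for $n\ge5$.

Bardestani and Mallahi-Karai~\cite{BM} extended the problem to an arbitrary field $F$ and a non-degenerate quadratic form $Q$ on $F^n$. All fields in this paper have characteristic different from $2$. The \emph{quadratic graph} $\QG_Q$ has vertex set $F^n$, and its edges are the pairs $v,w$ with $Q(v-w)=1$. When $Q$ is the sum of $n$ squares we write $\chi(F^n)$ for its chromatic number. The main theorem of~\cite{BM} says that over a local field of characteristic zero, the \emph{Borel} chromatic number of $\QG_Q$ is finite exactly when $Q$ is anisotropic. Davies~\cite{spacetime} later showed that a theorem of Graham removes the Borel hypothesis for isotropic forms in characteristic zero. Madore~\cite{Madore} obtained upper bounds over several fields by reduction modulo a valuation.

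Anisotropic forms over general fields lie outside all of these results. The classical values $\chi(\QQ^2)=\chi(\QQ^3)=2$ and $\chi(\QQ^4)=4$ (see~\cite{Woodall,BP}) suggest that the answer should vary wildly with the field. These three graphs are, however, disconnected. Our main result says that connected quadratic graphs produce no finite value other than the Euclidean one.

\begin{theorem}\label{main}
Let $Q$ be a non-degenerate quadratic form in $n\ge2$ variables over an infinite field $F$, and suppose that $\QG_Q$ is connected. Then
\begin{equation}\label{formula}
\chi(\QG_Q)=\begin{cases}\chi(\RR^n)&\text{if $Q$ is positive definite for some ordering of $F$,}\\ \infty&\text{otherwise.}\end{cases}
\end{equation}
\end{theorem}

In fact, it is enough to connect the points that are rational over a field of definition. Theorem~\ref{main} is the case $k=F$ of the next statement, in an orthogonal basis that starts with a unit vector.

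\begin{theorem}\label{general}
Let $k$ be an infinite subfield of $F$, let $n\ge2$, and let $Q=d_1x_1^2+\dots+d_nx_n^2$ with $d_1=1$ and $d_i\in k^\times$. If $k^n$ lies in a single connected component of the graph $\QG_Q$ on $F^n$, then \eqref{formula} holds.
\end{theorem}

\begin{corollary}\label{squares}
{\rm(a)} Let $F$ be any infinite field and let $n\ge5$. Then $\chi(F^n)=\chi(\RR^n)$ if $F$ is formally real, and $\chi(F^n)=\infty$ otherwise.

{\rm(b)} For every $n\ge3$ we have $\chi(\QQ(\sqrt2)^n)=\chi(\RR^n)$.
\end{corollary}

\begin{proof}
In positive characteristic the form is isotropic, and Proposition~\ref{isotropic} applies. In characteristic zero take $k=\QQ$. The component of $0$ is a group stable under multiplication by $2x$ whenever $x$ is a coordinate of a unit vector (Section~\ref{ssn:norm}). So it suffices to show that these numbers $2x$ generate a ring containing $1/p$ for every prime $p$. For odd $p$, use $(2a,2b,a^2+b^2-1)/(a^2+b^2+1)$ with $p\mid a^2+b^2+1$. For $p=2$, use $\frac14(1,1,1,2,3)$ in (a) and $\frac14(1,1-2\sqrt2,2+\sqrt2)$ in (b).
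\end{proof}

The case $F=\QQ$ of (a) is the theorem of Davies quoted above. Part (b) confirms his conjecture in~\cite{Davies} that $\chi(\RR^3)$ is attained over a real quadratic field. Part (a) also shows that the dichotomy of~\cite{BM} fails for general fields: over a field of level $8$, the sum of five squares is anisotropic and yet its graph has infinite chromatic number.

We now outline the proof. As in~\cite{OAI,KKV}, we pass to a random coloring that is invariant under translations and under the rotations of a plane, and we project it onto its continuous part. Three difficulties are new.

First, $F$ carries no topology, and the proof has to produce the ordering. We use the stable norm of the graph metric, and obtain the ordering from a character of a Banach algebra.

Second, the rigidity theorem of~\cite{OAI} says that, over the real algebraic numbers, a rotation-invariant measure on characters is a mixture of Haar measure and continuous characters. Other fields carry many more invariant measures. For instance, on $\QQ(t)$ with the involution $t\mapsto1/t$ there is a Gaussian measure with Fourier transform $\exp(-\int_{|t|=1}|z|^2)$. We prove a substitute that needs no classification: one non-zero Fourier coefficient forces concentration near the trivial character (Proposition~\ref{rigidity}). The mechanism is that $zw$ and $z\bar w$ have the same length, although they look very different when expanded as polynomials in a generic rotation. The idea of attacking such a statement with Furstenberg's structure theory is, to our knowledge, due to~\cite{OAI}, but we use no result of that paper.

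Third, for $n\ge3$ we cannot average over the whole orthogonal group, which need not be amenable, and distinct planes need not be isometric. We pass from one plane to the whole sphere by random products of reflections and a valuation argument in an ultrapower.

In~\cite[Question 1]{BM} it is asked whether the Borel chromatic number of $\QQ_p^2$ stays bounded as $p$ runs through the primes $p\equiv3\pmod4$. Theorem~\ref{general} shows that even the ordinary chromatic number does not.

\begin{theorem}\label{app}
We have $\chi(\QQ_p^2)\to\infty$ as $p\to\infty$.
\end{theorem}

\begin{remark}
Our results do not determine $\chi(\RR^n)$ itself. They also say nothing about a graph that violates the hypothesis of Theorem~\ref{general}, and this leaves the following question.
\end{remark}

\begin{question}
Suppose that $\chi(\QG_Q)$ is finite. Must the component of $0$ admit an additive graph homomorphism to the unit-distance graph of $\RR^n$, or to a finite Cayley graph?
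\end{question}

Section~\ref{prel} collects the tools and constructs the stable norm. Section~\ref{measures} treats invariant measures in the plane. Theorem~\ref{general} is proved in Section~\ref{proof} and Theorem~\ref{app} in Section~\ref{application}.

%=====================================
\section{Preliminaries}\label{prel}

\subsection{Ergodic theory and random colorings}\label{ssn:erg}

For a countable abelian group $A$ we write $\widehat A=\operatorname{Hom}(A,\RR/\ZZ)$, and $\widehat\mu(z)=\int e^{2\pi i\xi(z)}\,d\mu(\xi)$ for a measure $\mu$ on $\widehat A$. The distance from $x\in\RR/\ZZ$ to $0$ is denoted by $|x|$. The symbol $\avg$ stands for the upper limit of averages along a F\o lner sequence. For a multiplicative abelian group $T$, the subgroup of $N$-th powers is $T^N$.

We use two standard results of ergodic theory; see~\cite[Chapters 3, 6 and 7]{Furstenberg}. The first is the uniform form of Szemer\'edi's theorem.

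\begin{theorem}\label{Sz}
Given $N$ and $\varepsilon>0$, there are $d_0$ and $c>0$ with the following property. If $\gamma$ preserves a probability measure $\mu$ and $\mu(Z)\ge\varepsilon$, then $\mu(Z\cap\gamma^{-d}Z\cap\dots\cap\gamma^{-Nd}Z)\ge c$ for some $1\le d\le d_0$.
\end{theorem}

Let a countable abelian group $T$ act on a standard probability space $X$, and let $\Y$ be a factor, that is, an invariant sub-$\sigma$-algebra. We say that $X$ is \emph{totally weakly mixing over} $\Y$ if, for every $N\ge1$, all $T^N$-invariant functions on the relative square $X\times_\Y X$ are $\Y$-measurable.

\begin{theorem}\label{WM}
If $X$ is totally weakly mixing over $\Y$, and $\varphi_m$ are bounded functions indexed by finitely many distinct integers $m$, then
\[
\avg_{s\in T}\Big\|\EE\Big(\prod_m\varphi_m\circ s^m\,\Big|\,\Y\Big)-\prod_m\EE(\varphi_m\mid\Y)\circ s^m\Big\|_2=0 .
\]
\end{theorem}

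This is Furstenberg's theorem on weakly mixing extensions. Its usual proof by van der Corput induction applies to $T$ without change, since it uses only relative weak mixing of the actions $s\mapsto s^N$, $N\neq0$.

Let $V$ be a countable vector space. A \emph{weighting} of $V$ with $q$ colors is a random map $p=(p_1,\dots,p_q):V\to[0,1]^q$ with $\sum_cp_c=1$ whose law is translation invariant. Its \emph{correlation} is the positive definite function
\[
\psi(v)=\sum_c\EE\,p_c(0)p_c(v).
\]
The laws of weightings form a compact convex set, on which $\psi(v)$ is continuous. Averaging the translates of a proper coloring of a Cayley graph of $V$ gives a weighting whose correlation vanishes on the connection set. If $T$ is a countable abelian group of linear maps, then averaging any weighting over $T$ gives a $T$-invariant one, whose correlation is a pointwise limit of averages of the functions $\psi(tv)$.

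\subsection{Quadratic graphs and the stable norm}\label{ssn:norm}

We keep the hypotheses of Theorem~\ref{general}. Let $V=F^n$, with standard basis $e_1,\dots,e_n$, and let $G$ be the orthogonal group of $Q$ over $F$. Put
\[
S=\{v\in V:Q(v)=1\},\qquad B(u,v)=Q(u+v)-Q(u)-Q(v).
\]
By Witt's theorem $G$ is transitive on $S$. For $u\in S$ let $r_u(v)=v-B(u,v)u$ be the reflection in $u$. The component of $0$ is the group $L$ generated by $S$. Let $R\subseteq F$ be the ring generated by the numbers $B(u,v)$ with $u,v\in S$. If $u,v,s\in S$ and $gu=s$ with $g\in G$, then
\begin{equation}\label{cosine}
B(u,v)s=gv-r_s(gv)\in S-S .
\end{equation}
Hence $L$ is an $R$-module. Since $B(L,L)\subseteq R$ and $k^n\subseteq L$, we get $k\subseteq R$ and $L=R^n$.

\begin{lemma}\label{scalar}
Multiplication by any $x\in k$ is a finite sum of elements of $G$.
\end{lemma}

\begin{proof}
For $u,w\in S$ the map $B(\cdot,u)w$ equals $g-gr_u$, where $gu=w$. Since $-1\in G$, this map is a sum of elements of $G$. By additivity the same holds for all $u,w\in L$. Finally, $x\cdot\mathrm{id}=\sum_iB(\cdot,e_i/2d_i)\,xe_i$.
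\end{proof}

Let $|v|_S$ be the graph distance from $0$ to $v\in L$. The \emph{stable norm} $\|v\|=\lim_m|mv|_S/m$ is a $G$-invariant seminorm on $L$. It vanishes in positive characteristic, and it is $\QQ$-homogeneous in characteristic zero. For $x\in R$ let $\|x\|$ be the least $C$ such that $\|xv\|\le C\|v\|$ for all $v\in L$. By \eqref{cosine}, $\|B(u,v)\|\le2$ for $u,v\in S$, so $\|x\|$ is always finite.

\begin{lemma}\label{banach}
Suppose that the stable norm is not identically zero.
\begin{itemize}
\item[(a)] The field $F$ has an ordering in which all the $d_i$ are positive.
\item[(b)] For every finite $X\subseteq\RR^n$ and $\eta>0$ there is a map $\phi:X\to L$ with the following property. If $x,x'\in X$ are at distance one, then for some $s\in S$ all coordinates of $\phi(x)-\phi(x')-s$ have seminorm less than $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The characteristic is zero, and the Hausdorff completion $\mathbb B$ of $R$ is a non-zero commutative unital real Banach algebra. Let $\sigma:\mathbb B\to\CC$ be any character. Then $|\sigma(x)|\le\|x\|$. Let $\mathfrak p$ be the kernel of $\sigma$ on $R$, and extend $\sigma$ to $R_{\mathfrak p}$.

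Fix $i\ge2$ and put $d=d_i$. For $x\in F$ with $1+dx^2\ne0$, the vector $s=((1-dx^2)e_1+2xe_i)/(1+dx^2)$ lies in $S$, and $B(s,e_1)=4/(1+dx^2)-2$. Hence
\[
\frac1{1+dx^2},\ \frac x{1+dx^2}\in R,\qquad\Big\|\frac1{1+dx^2}\Big\|\le1 .
\]
The elements $1/(1+dx^2)$ and $dx^2/(1+dx^2)$ add up to $1$, so one of them is a unit of $R_{\mathfrak p}$. Thus $x$ or $1/x$ lies in $R_{\mathfrak p}$. If $1+dx^2=0$, apply this to $2x$. So $R_{\mathfrak p}$ is a valuation ring of $F$, and $\sigma$ embeds its residue field in $\CC$.

For $x\in R_{\mathfrak p}$ and small rational $r$ we have $|1+r^2\sigma(d)\sigma(x)^2|\ge1$. Therefore $\operatorname{Re}(\sigma(d)\sigma(x)^2)\ge0$. A non-real subfield of $\CC$ is dense, and $\sigma(d)\neq0$. It follows that the residue field is real and that $\sigma(d)>0$. By the Baer-Krull theorem~\cite{EP}, the ordering of the residue field lifts to $F$. This proves (a).

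Since $\sigma$ was arbitrary, the spectrum of $d_i$ in $\mathbb B$ lies in $(0,M^2)$ for some integer $M$. The binomial series for $M^{-1}(1-(1-d_i/M^2))^{-1/2}$ has partial sums in $k$, and it converges to some $c_i\in\mathbb B$ with $d_ic_i^2=1$. In particular $c_1=1$. The linear map $\iota(x)=(c_ix_i)_i$ sends $\RR^n$ into the closure of $k^n$ in $\mathbb B^n$, and $Q(\iota x)=|x|^2$.

Let $x\ne e_1$ be a unit vector of $\RR^n$, and let $w_j\in k^n$ tend to $\iota(e_1-x)$. Then $Q(w_j)$ tends to a positive real number, and the vectors $e_1-B(e_1,w_j)w_j/Q(w_j)\in S$ tend to $\iota(x)$. So $\iota$ maps the Euclidean unit sphere into the closure of $S$. Any $\phi:X\to k^n$ close enough to $\iota$ now satisfies (b).
\end{proof}

%=====================================
\section{Rotation-invariant measures in the plane}\label{measures}

In this section $K/F$ is a quadratic extension of countable fields, with conjugation $z\mapsto\bar z$, and $T=\{u\in K:u\bar u=1\}$. We assume that $F$ is not algebraic over a finite field. Then $T$ has elements of infinite order. Indeed, if $K=F(\sqrt d)$, one can take $(x+\sqrt d)/(x-\sqrt d)$ with a suitable integer $x$ in characteristic zero, and with $x^2/d$ transcendental in positive characteristic.

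The group $T$ acts on $\widehat K$ by $(u\xi)(z)=\xi(uz)$. All measures are Borel probability measures on $\widehat K$. We will constantly use that $\bar w\in Tw$ for every $w\in K$. For $t\in T$, $z\in K$ and $\ell\geq1$, consider the open set
\[
U_\ell(t,z)=\{\xi\in\widehat K:\ |\xi(t^iz)|<1/\ell\ \text{ for }|i|\le\ell\}.
\]

\begin{definition}
A measure $\mu$ is \emph{concentrated} if there are $t\in T$ of infinite order and $\delta>0$ such that, for every $\ell$, some $z\ne0$ satisfies $\mu(U_\ell(t,z))\ge\delta$.
\end{definition}

Note that if $\nu$ is concentrated and $\nu\ll\mu$, then $\mu$ is concentrated. Our first goal is the following.

\begin{proposition}\label{rigidity}
If $\mu$ is $T$-invariant and $\widehat\mu(z)\ne0$ for some $z\ne0$, then $\mu$ is concentrated.
\end{proposition}

\subsection{Concentration is an open condition}

We begin with an algebraic substitute for a small complex number.

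\begin{lemma}\label{contract}
Let $t\in T$ have infinite order, let $N\ge1$ and let $\rho>0$. There is $u\in T$ in the field generated by $t$ such that $a=u^N-t^N$ is non-zero and
\[
Da=\sum_{\gamma\in\Sigma}n_\gamma\gamma,\qquad\sum_{\gamma\in\Sigma}|n_\gamma|\le\rho D,
\]
for some integers $D\ge1$ and $n_\gamma$, and some finite set $\Sigma\subseteq\langle t,u^N\rangle$ containing $u^N$ and $t^N$. Consequently, if $4D\eta\le1$ and $|\xi(\gamma z)|\le\eta$ for all $\gamma\in\Sigma$, then $|\xi(az)|\le\rho\eta$.
\end{lemma}

\begin{proof}
Let $r$ be a large integer, divisible by the characteristic if that is positive. Put $u=(rt+1)/(t+r)$ and $D=r^N$. Expanding $(t+r)^Nu^N=(rt+1)^N$ gives the identity, with $\sum|n_\gamma|\le2((r+1)^N-r^N)$. In positive characteristic $u=t^{-1}$, and in characteristic zero $r\mapsto u$ is injective. So $a\ne0$ for large $r$. For the last claim, $|\xi(az)|\le2\eta\le1/(2D)$, and hence $D|\xi(az)|=|\xi(Daz)|\le\rho D\eta$.
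\end{proof}

The next lemma spreads smallness from a finite set of rotations to almost all rotations.

\begin{lemma}\label{spread}
Let $t\in T$ have infinite order, let $N\ge1$ and let $\varepsilon>0$. There are $\ell$ and a non-zero $\theta\in\ZZ[t,t^{-1}]\subseteq K$ such that, for every $T^N$-invariant $\mu$, every $z\in K$ and every $\gamma\in T^N$,
\[
\mu\{\xi\in U_\ell(t,z):\ |\xi(\theta\gamma^Nz)|\ge\varepsilon\}\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $A=\ZZ[t,t^{-1}]$. We first find $\theta$, depending only on $t,N,\varepsilon$ and not on $K$, such that
\begin{equation}\label{exact}
Z=\{\xi:\ \xi(Az)=0,\ \xi(\theta\gamma^Nz)\ne0\}\quad\text{has measure less than }\varepsilon/2 .
\end{equation}
Take $d_0$ and $c$ from Theorem~\ref{Sz} for $N$ and $\varepsilon/2$, and put $\kappa=c/3$. Let $I$ be the set of all $x+yt$, where $x,y$ range over a large finite subset of the infinite ring $\ZZ[t+\bar t\,]$. By the Schwartz-Zippel lemma, a non-zero polynomial of degree at most $Nd_0$ vanishes at $(b,\bar b)$ for fewer than $\kappa|I|$ elements $b\in I$. Cramer's rule then gives a non-zero $\vartheta\in A$ such that $\vartheta$ times any coefficient of such a polynomial is an $A$-linear combination of its values on any set of at least $\kappa|I|$ of these points. Put $\theta=\vartheta^J$ with $J>1/\kappa$.

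Suppose that \eqref{exact} fails. Choose $d\le d_0$ such that $Z'=\bigcap_{i=0}^N\gamma^{-id}Z$ has measure at least $c$. Let $E_j$ be the set of $\xi$ that vanish on $A\vartheta^j\binom Ni\gamma^{id}z$ for all $0\le i\le N$. These sets increase with $j$ and contain $Z'$. Fix $j<J$ with $\mu(E_{j+1}\setminus E_j)\le\kappa$.

Consider the polynomial
\[
W(X,Y)=(\gamma-Y)^N\big(1+X\gamma+\dots+X^{d-1}\gamma^{d-1}\big)^N .
\]
For $b\in A$ we have $\gamma-\bar b\in T(1-b\gamma)$, and therefore $W(b,\bar b)\in T^N(1-b^d\gamma^d)^N$. Every $\xi\in E_j$ vanishes on $A\vartheta^j(1-b^d\gamma^d)^Nz$. By invariance, the set of $\xi$ that vanish on $A\vartheta^jW(b,\bar b)z$ has measure at least $\mu(E_j)$. Let $E$ be the set of $\xi$ that do so for at least $\kappa|I|$ elements $b\in I$. Then $\mu(E)\ge\mu(E_j)-\kappa$.

Each $\xi\in E$ vanishes on $A\vartheta^{j+1}wz$ for every coefficient $w$ of $W$. The constant coefficient is $\gamma^N$, so $E$ is disjoint from $Z'$. Moreover $X^NW(X,1/X)=(X^d\gamma^d-1)^N$, so $E\subseteq E_{j+1}$. Thus $c\le\mu(E_{j+1}\setminus E)\le2\kappa$. This contradiction proves \eqref{exact}.

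Now suppose that for every $\ell$ there is a counterexample $(\mu_\ell,z_\ell,\gamma_\ell)$ to the lemma with this $\theta$. After rescaling we may assume that $z_\ell=1$. Let $\gamma$ be the class of $(\gamma_\ell)$ in a non-principal ultrapower of $K$. The field $K'=K(\gamma)$ is countable and stable under conjugation. The ultralimit of the functions $\widehat\mu_\ell$ is positive definite on $K'$ and invariant under $N$-th powers of elements of norm one. The corresponding measure gives mass at least $\varepsilon$ to the closed set $\{\xi(A)=0,\ |\xi(\theta\gamma^N)|\ge\varepsilon\}$. This contradicts \eqref{exact} for $K'$.
\end{proof}

\begin{lemma}\label{open}
Let $t\in T$ have infinite order, let $N\ge1$ and let $\delta>0$. There is $\ell$ such that every $T^N$-invariant measure $\mu$ with $\mu(U_\ell(t,z))\ge\delta$ for some $z\ne0$ is concentrated. In particular, the concentrated measures form a weakly open subset of the $T^N$-invariant measures.
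\end{lemma}

\begin{proof}
We first show that a large value of a character cannot be isolated. Put $m_0=\lceil8/\delta\rceil$ and $h=3Nm_0$. For $s\in T$ choose $v=v(s)\in T^N$ with $(1+s+s^3)^N=v(1+s^2+s^3)^N$. Given $\xi$, $w\in K$ and $1\le|m|\le m_0$, put $x_i=\xi(s^iw)$ and $x_i'=\xi(v^ms^iw)$. We claim that for some $C=C(N,\delta)\geq1$ and all $\eta>0$:
\begin{equation}\label{isolated}
\text{if at most one $|x_i|$ and at most one $|x_i'|$ with $|i|\le h$ exceeds $\eta$, then $|x_0|\le C\eta$.}
\end{equation}
Let $P,P^*$ be the polynomials $(1+X+X^3)^{N|m|}$ and $(1+X^2+X^3)^{N|m|}$, ordered so that $P(s)=v^mP^*(s)$. Both are monic of degree $h'\le h$ and have constant term $1$. For all $i$,
\[
\textstyle\sum_jP_jx_{i+j}=\sum_jP^*_jx'_{i+j}.
\]
We may assume that the exceptional $x_i$ is $x_0$. If $x_0'$ is not exceptional, then one of the equations with $i=0$ and $i=-h'$ contains no exceptional $x'$, and it gives $x_0=O(\eta)$. If $x_0'$ is exceptional, then $P_jx_0-P_j^*x_0'=O(\eta)$ for every $j$. Taking $j=0$ first, we get $(P_j-P_j^*)x_0=O(\eta)$ for every $j$. The integers $P_j-P_j^*$ have no common prime factor, by unique factorization in $\FF_p[X]$. This proves \eqref{isolated}.

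Put $t_1=t^{N^2}$ and apply Lemma~\ref{contract} to $t_1$, with exponent $N^2$ and $\rho=1/(2C)$. We obtain $a$, $D$, $\Sigma$ and a two-generator group $\Delta\subseteq T^{N^2}$ containing $t_1$ and $\Sigma$. Let $\I$ be the $\sigma$-algebra of $\Delta$-invariant sets, and put $\eta=1/(4CD)$. Let $\varepsilon_0$ be small in terms of these data, and set $\varepsilon_{j+1}=\varepsilon_j^{3/2}$. Take $\ell$ and $\theta$ from Lemma~\ref{spread} with $\varepsilon=\min(\eta,\delta\varepsilon_0/2)$. Define
\[
z_j=a^j\theta z,\qquad E_j=\{|\xi(z_j)|>2^{-j}\eta\},\qquad p_j=\mu(E_j\mid\I).
\]
Averaging Lemma~\ref{spread} over $\gamma^N\in\Delta$ shows that the integral of $p_0$ over $U_\ell(t,z)$ is at most $\varepsilon$. Hence $\mu(p_0\le\varepsilon_0)\ge\delta/2$.

For $s\in\Delta$ let $R_{j,s}$ be the sum of $\mu(s^{-i}E_j\cap s^{-i'}E_j\mid\I)$ over distinct $i,i'\in[-h,h]$. By \eqref{isolated} and Lemma~\ref{contract}, almost everywhere
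\begin{equation}\label{recursion}
p_{j+1}(\xi)\le|\Sigma|\,\big(R_{j,s}(\xi)+R_{j,s}(v^m\xi)\big)\qquad(1\le|m|\le m_0).
\end{equation}
The group $\Delta^r$ has index at most $r^2$ in $\Delta$. So the conditional probability of $E_j$ given the $\Delta^r$-invariant sets is at most $r^2p_j$. By the mean ergodic theorem, the averages of $R_{j,s}$ over $s\in\Delta$ converge in $L^1$ to a function bounded by $C'p_j^2$, where $C'$ depends only on $h$.

Fix $J$, and let $Z_s$ be the set on which, for some $j\le J$, both $p_j\le\varepsilon_j$ and $2|\Sigma|R_{j,s}>\varepsilon_{j+1}$. By Markov's inequality and the choice of $\varepsilon_0$,
\[
\avg_{s\in\Delta}\mu(Z_s)\le2|\Sigma|C'\sum_j\varepsilon_j^{1/2}<\delta/4 .
\]
Fix $s$ such that $\Omega=\{p_0\le\varepsilon_0\}\setminus Z_s$ has measure at least $\delta/4$. Outside a set of measure at most $1/m_0\le\delta/8$, every $\xi\in\Omega$ has $v^m\xi\in\Omega$ for some $1\le m\le m_0$. For such a pair, \eqref{recursion} with $\pm m$ shows by induction that $p_j\le\varepsilon_j$ at both points for all $j\le J$. Thus $\mu(p_J\le\varepsilon_J)\ge\delta/8$. For any $\ell'$ and all large $J$ it follows that $\mu(U_{\ell'}(t_1,z_J))\ge\delta/8-(2\ell'+1)\varepsilon_J\ge\delta/9$.
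\end{proof}

\subsection{Weakly mixing and compact extensions}

Let $\mu$ be $T$-invariant and let $\Y$ be a factor. Put $g_w=\EE(e^{2\pi i\xi(w)}\mid\Y)$, so that $g_{uw}=g_w\circ u$ for $u\in T$. Let $\mu_\Y$ be the law of $\xi-\xi'$ under the relative square over $\Y$. It is $T$-invariant, and $\widehat{\mu_\Y}(w)=\|g_w\|_2^2$. The proof of the next lemma is in the spirit of the Darmois-Skitovich characterization of Gaussian laws.

\begin{lemma}\label{gauss}
Suppose that $(\widehat K,\mu)$ is totally weakly mixing over $\Y$, and that $\widehat\mu(z)\ne0$ for some $z\ne0$. Then $\mu_\Y$ is concentrated.
\end{lemma}

\begin{proof}
Fix a typical point $\xi_0$ and put $f(w)=-\log|g_w(\xi_0)|\in[0,\infty]$. For a Laurent polynomial $\sB=\sum\sB_mX^m$ over $K$, put $\sB^*=\sum\overline{\sB_m}X^{-m}$. We claim that for every $\sB$ there is an even function $f':K\to[0,\infty]$ such that
\begin{equation}\label{flip}
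\sum_mf\big((\sA\sB)_m\big)=\sum_mf'\big((\sA\sB^*)_m\big)\qquad\text{for all }\sA\in K[X,X^{-1}].
\end{equation}

We may assume that $(|g_w(\xi_0)|)_w\in[0,1]^K$ lies in the support of the law of $(|g_w|)_w$. Let $O\subseteq\widehat K$ be the preimage of a neighborhood of this point, so that $\mu(O)>0$. Fix $\ell$ and a finite list of polynomials $\sA$. By Theorem~\ref{Sz} there are $d_0$ and $c>0$ such that every element of $T$ has a power $s$, with exponent at most $d_0$, for which $O'=\bigcap_{|m|\le\ell}s^{-m}O$ has measure at least $c$. Apply Theorem~\ref{WM} to all $d_0$ exponents at once. It lets us choose such an $s$ for which $g_{P(s)}$ is as close in $L^2$ as we wish to $\prod_mg_{P_m}\circ s^m$, for each $P=\sA\sB$ and $P=\sA\sB^*$ from the list.

Now $\sB(s)=u\sB^*(s)$ for some $u\in T$. Hence there is $\xi\in O'$ for which
\[
\prod_m|g_{(\sA\sB)_m}(s^m\xi)|\qquad\text{and}\qquad\prod_m|g_{(\sA\sB^*)_m}(s^mu\xi)|
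\]
are as close as we wish for every $\sA$ in the list. Shrink the neighborhood, enlarge $\ell$ and the list, and pass to a limit. We obtain functions $f'_m$ with $\sum_mf((\sA\sB)_m)=\sum_mf'_m((\sA\sB^*)_m)$ for all $\sA$. Replacing $\sA$ by $X^j\sA$ replaces $f'_m$ by $f'_{m+j}$. So \eqref{flip} holds if we let $f'(w)$ be a fixed Banach limit of $(f'_m(w))_{m\in\ZZ}$ when this sequence is bounded, and $\infty$ otherwise.

First take $\sB=1+X+X^{10}$. Constant $\sA$ gives $f'=f$. The choice $\sA=x+yX-yX^{10}$ gives
\[
f(x)+2f(y)+f(x+y)+f(x-y)=3f(x)+4f(y).
\]
Therefore $M=\{f<\infty\}$ is a group, on which $f$ obeys the parallelogram law. So $\sqrt f$ is subadditive and $\ZZ$-homogeneous on $M$.

Next let $\gamma\in T$ and $x\in M$. By Poincar\'e recurrence, $\gamma^dx\in M$ for some $d\ge2$. Take $h>2d$, $\beta=1+X^h$ and $\sB=\beta-\gamma X$, and let $f'$ correspond to this $\sB$. For $\sA=x\sum_{i<d}\beta^{d-1-i}\gamma^iX^i$ we have $\sA\sB=x(\beta^d-\gamma^dX^d)$, so the left side of \eqref{flip} is finite. The coefficients of $X^{-h}$ and $X^{-1}$ in $\sA\sB^*$ are $x$ and $-\gamma^{-1}x$. Hence $f'(x)$ and $f'(\gamma^{-1}x)$ are finite. For any $y\in K$, the choices $\sA=y$ and $\sA=y(1-X^h)$ give
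\[
2f(y)+f(\gamma y)=2f'(y)+f'(\gamma^{-1}y),\qquad f(y)+f(\gamma y)=f'(y)+f'(\gamma^{-1}y).
\]
The first equation with $y=x$ shows that $\gamma x\in M$. So $M$ is $T$-invariant. For $y\in M$ the two equations then give $f'(y)=f(y)$ and $f'(\gamma^{-1}y)=f(\gamma y)$. Hence $f$ is $T^2$-invariant on $M$.

Let $t\in T^2$ have infinite order, and take $a$ from Lemma~\ref{contract} with $N=2$ and $\rho=1/2$. Then $f(ay)\le f(y)/4$ for $y\in M$. So on the set $\{g_z\ne0\}$, which has positive measure, $|g_{t^ia^jz}|\to1$ as $j\to\infty$ for every $i$. On that set the conditional law of $(\xi-\xi')(t^ia^jz)$ therefore tends to the point mass at $0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigidity}]
We first show that $\mu_\Y$ is concentrated when $\Y$ is trivial. Suppose not. Along a chain of factors, the measures $\mu_\Y$ converge weakly to the measure attached to the join of the chain. By Lemma~\ref{open} and Zorn's lemma, there is a maximal factor $\Y$ for which $\mu_\Y$ is not concentrated. Let $\pi_\xi$ be the conditional measures over $\Y$.

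By Lemma~\ref{gauss}, for some $N$ the relative square carries a bounded $T^N$-invariant function that is not $\Y$-measurable. Let $\Y'$ be generated by $\Y$ and the functions
\[
(H*\varphi)(\xi)=\int H(\xi,\xi')\varphi(\xi')\,d\pi_\xi(\xi'),
\]
where $H$ is bounded and $T^N$-invariant and $\varphi$ is bounded. Since $T$ is abelian, $\Y'$ is a factor. If $\Y'=\Y$, then each such $H$ is a function of $\xi'$ alone, by symmetry also of $\xi$ alone, and hence is $\Y$-measurable. So $\Y'\ne\Y$, and $\mu_{\Y'}$ is concentrated.

Choose kernels $H_1,H_2,\dots$ that suffice to generate $\Y'$. On each fiber over $\Y$, the formula
\[
D_j(\xi,\xi')=\sum_{i\le j}\|H_i(\xi,\cdot)-H_i(\xi',\cdot)\|_{L^2(\pi_\xi)}
\]
defines a separable pseudometric, and $D_j$ is $T^N$-invariant. By separability, the ball of radius $1/j$ around almost every $\xi$ has positive $\pi_\xi$-measure. Sample $\xi$ from $\mu$, then $\zeta$ from $\pi_\xi$ conditioned on this ball, and then $\xi'$ afresh from the conditional law of $\xi$ given $\zeta$. The law $\lambda_j$ of $(\xi,\xi')$ is $T^N$-invariant and has both marginals equal to $\mu$. It is absolutely continuous with respect to the relative square over $\Y$, and it satisfies $D_j\le2/j$. Hence $\|\varphi(\xi)-\varphi(\xi')\|_{L^2(\lambda_j)}\to0$ when $\varphi$ is a generator of $\Y'$, and so for every bounded $\Y'$-measurable $\varphi$.

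Resample $\xi$ and $\xi'$ independently from their conditional measures over $\Y'$, and let $\nu_j$ be the law of the difference. Then $\nu_j$ is $T^N$-invariant and $\nu_j\ll\mu_\Y$. By the previous paragraph, the Fourier coefficients of $\nu_j$ converge to those of $\mu_{\Y'}$. By Lemma~\ref{open}, $\nu_j$ is concentrated for large $j$. So $\mu_\Y$ is concentrated, a contradiction.

Thus there are $t$ and $\delta$ such that, for every $\ell$, some translate $C$ of some set $U_{2\ell}(t,w)$ with $w\ne0$ has $\mu(C)\ge\delta$. By Cauchy-Schwarz, $\mu(C\cap t^{-i}C)\ge\delta^2/2$ for some $i\ge1$. This intersection lies in $U_\ell(t,(t^i-1)w)$, so $\mu$ is concentrated.
\end{proof}

\subsection{Small vectors for ergodic measures}

Now suppose that $K=F(\sqrt d)$, where $d$ lies in a subfield $k\subseteq F$ that is not algebraic over a finite field. Put $K_0=k(\sqrt d)$ and $T_0=T\cap K_0$, and fix $t\in T_0$ of infinite order. The letter $\omega$ will denote an ergodic $T$-invariant measure on $\widehat K$, and we write $p(z,\eta)=\omega(|\xi(z)|>\eta)$.

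\begin{lemma}\label{square}
There are $a\in k^\times$, $C\ge1$ and $\eta_1>0$ such that $p(az,\eta/2)\le Cp(z,\eta)^2$ for all $\omega$, all $z\in K$ and all $\eta\le\eta_1$.
\end{lemma}

\begin{proof}
For $s_1,s_2\in T$ write $1+s_1+s_2=u(1+\bar s_1+\bar s_2)$ with $u\in T$. Put $x_{i,j}=\xi(s_1^is_2^jz)$ and $x'_{i,j}=\xi(us_1^is_2^jz)$. Then
\begin{equation}\label{triangle}
x_{i,j}+x_{i+1,j}+x_{i,j+1}=x'_{i,j}+x'_{i-1,j}+x'_{i,j-1}.
\end{equation}
Call an entry \emph{large} if its size exceeds $\eta$. Assume that neither array has two large entries with indices in $[-5,5]^2$ whose difference is a primitive vector. By ergodicity, the probability that this fails, averaged over $s_1$ and $s_2$, is $O(p(z,\eta)^2)$.

Suppose that $|x_{0,0}|>5\eta$. Then each of the equations \eqref{triangle} at $(0,0)$, $(-1,0)$ and $(0,-1)$ has a large entry on its right side. The entries involved sit at the vertices and edge midpoints of the triangle with vertices $(0,0)$, $(-2,0)$, $(0,-2)$. A large entry at a midpoint would be the only large one among these six, and it is absent from one of the three equations. So no midpoint is large. Hence $x'_{0,0}$ and $x'_{-2,0}$ are large and lie within $4\eta$ of $x_{0,0}$. The equations at $(1,0)$ and $(-2,0)$ now show that $x_{\pm2,0}$ lie within $8\eta$ of $x_{0,0}$. The same argument applies if $|x_{2,0}|>5\eta$. In all cases $|x_{0,0}-x_{2,0}|\le10\eta$.

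Thus $\avg_sp((1-s^2)z,10\eta)=O(p(z,\eta)^2)$. Since $1-t^2=(1-s^2)-t^2(1-(s/t)^2)$, we get $p((1-t^2)z,20\eta)=O(p(z,\eta)^2)$. Take $a_0$ from Lemma~\ref{contract} with $N=1$ and $\rho=1/160$, and put $a=(1-\bar t^{\,2})\bar a_0\cdot a_0(1-t^2)$. The factor $(1-\bar t^{\,2})\bar a_0$ is a sum of four elements of $T$, so the lemma follows by a union bound.
\end{proof}

Fix $\eta_0=\min(\eta_1,1/(2C))$, and call $z$ \emph{small} for $\omega$ if $p(z,\eta_0)\le\eta_0$. Iterating Lemma~\ref{square} gives
\begin{equation}\label{doubly}
p(a^jz,2^{-j})\le2^{-2^j}\qquad\text{for all small $z$ and all $j\ge0$}.
\end{equation}
For $x\in F$, the element $u=(x+\bar t\,)/(x+t)$ lies in $T$ and satisfies
\begin{equation}\label{dress}
\frac1{x+t}=\frac{1-u}{t-\bar t}.
\end{equation}
In particular $K_0$ is the fraction field of $\ZZ[T_0]$. So for a finite set $\Theta\subseteq K_0^\times$ there is $\theta_0\in k^\times$ with $\theta_0/\theta'\in\ZZ[T_0]$ for all $\theta'\in\Theta$. Put $\theta=a^j\theta_0\in k^\times$ with $j$ large. By \eqref{doubly}, for every $\omega$:
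\begin{equation}\label{common}
\text{if $\theta_1z_1$ and $\theta_2z_2$ are small, with $\theta_1,\theta_2\in\Theta$, then $\theta(z_1+z_2)$ is small.}
\end{equation}

Let $\U$ be a non-principal ultrafilter on $\mathbb N$, and let $F^\U$, $K^\U$, $T^\U$ be the ultrapowers. For a fixed $\omega$, let $\fa$ be the set of $z=(z_m)\in K^\U$ such that, for some $\theta\in K_0^\times$, the element $\theta z_m$ is small for $\U$-almost all $m$. By \eqref{common} we may always take $\theta\in k^\times$, and $\fa$ is a module over the ring $\mathcal O=K_0[T^\U]$.

\begin{lemma}\label{module}
{\rm(a)} If $\lim_\U|\widehat\omega(z_m)|>0$, then $(z_m)\in\fa$.

{\rm(b)} Let $x_1,\dots,x_r\in\fa\cap F^\U$ and $y\in F^\U$. Suppose that $|y|\le\max_i|x_i|$ for every valuation $|\cdot|$ of $F^\U$, of any rank, that is trivial on $k$. Then $y\in\fa$.
\end{lemma}

\begin{proof}
(a) Let $\mu$ be the $\U$-limit of the laws of the characters $x\mapsto\xi(xz_m)$ of $K_0$. It is $T_0$-invariant and $\widehat\mu(1)\ne0$. By Proposition~\ref{rigidity} for $K_0/k$, it is concentrated, with parameters $t'\in T_0$ and $\delta\le1$, say. Take $\ell$ and $\theta\in K_0^\times$ from Lemma~\ref{spread} for $K$ and $t'$, with $N=1$ and $\varepsilon=\delta\eta_0/2$. There is $w\in K_0^\times$ such that $\omega(U_\ell(t',wz_m))\ge\delta/2$ for almost all $m$. Average the conclusion of Lemma~\ref{spread} over $\gamma\in T$. By ergodicity we get $(\delta/2)\,p(\theta wz_m,\eta_0)\le\varepsilon$. So $\theta wz_m$ is small.

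(b) We use an argument going back to Dress~\cite{Dress}. Let $\mathfrak m$ be a maximal ideal of $\mathcal O$ and let $x\in F^\U$. By \eqref{dress}, both $t/(x+t)$ and $x/(x+t)$ lie in $\mathcal O$. They add up to $1$, so one of them is a unit of $\mathcal O_{\mathfrak m}$. Hence $x$ or $1/x$ lies in $\mathcal O_{\mathfrak m}$. Thus $\mathcal O_{\mathfrak m}\cap F^\U$ is a valuation ring containing $k$. By hypothesis $y\in x_i\mathcal O_{\mathfrak m}\subseteq\fa_{\mathfrak m}$ for some $i$. Since this holds for every $\mathfrak m$, we have $y\in\fa$.
\end{proof}

%=====================================
\section{Proof of the main theorem}\label{proof}

We return to the notation of Section~\ref{ssn:norm}. The upper bound is easy. If $Q$ is positive definite for an ordering of $F$, then it becomes a sum of squares over the real closure. By Tarski's transfer principle, every finite subgraph of $\QG_Q$ then maps homomorphically to the unit-distance graph of $\RR^n$. The de Bruijn-Erd\H os theorem gives $\chi(\QG_Q)\le\chi(\RR^n)$.

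It remains to prove the following statement.
\begin{equation}\label{goal}
\text{If $\QG_Q$ is $q$-colorable, then $\chi(\RR^n)\le q$ and some ordering of $F$ makes all $d_i$ positive.}
\end{equation}
We may assume that $k$ and $F$ are countable. Indeed, replace $k$ by a countably infinite subfield containing the $d_i$. Every finite subset of $F$ lies in a countable subfield over which $k^n$ is still in one component. Finally, the required ordering exists on $F$ as soon as it exists on all these subfields.

\subsection{The case of isotropic forms and of locally finite fields}

In characteristic zero the next proposition is due to Davies~\cite{spacetime}. The proof below works in all characteristics. It uses averages that are both additively and multiplicatively invariant, as in~\cite{BeMo}.

\begin{proposition}\label{isotropic}
If $Q$ is a non-degenerate isotropic form over an infinite field $F$, then $\chi(\QG_Q)=\infty$.
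\end{proposition}

\begin{proof}
We may assume that $F$ is countable and that $Q(x,y)=xy$. A finite coloring gives a weighting invariant under the maps $(x,y)\mapsto(tx,y/t)$. Its correlation is $\widehat\mu$ for an invariant finite measure $\mu$ on $\widehat F\times\widehat F$ with $\mu(\{0\})>0$, and $\widehat\mu(t,1/t)=0$ for all $t\ne0$. We average over $t$ along probability measures on $F^\times$ that are asymptotically invariant under the affine group of $F$, which is amenable.

The restriction of $\mu$ to $\{\xi_1=0\}$ has a Fourier transform that depends only on $y$ and is constant for $y\neq0$. So it contributes exactly $\mu(\{0\})$. To reach a contradiction, it suffices to show that the averages of $e^{2\pi i(\xi_1(t)+\xi_2(1/t))}$ tend to $0$ when $\xi_1\ne0$.

Take a large finite set $\Lambda\subseteq F^\times$ with $|\Lambda+\Lambda|\le2|\Lambda|$. Replace $t$ by $t/\lambda$ and average over $\lambda\in\Lambda$. By Cauchy-Schwarz,
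\[
\Big|\sum_\lambda e^{2\pi i(\xi_1(t/\lambda)+\xi_2(\lambda/t))}\Big|^4\le2|\Lambda|\sum_{\lambda_1+\lambda_2=\lambda_3+\lambda_4}e^{2\pi i\xi_1(t(1/\lambda_1+1/\lambda_2-1/\lambda_3-1/\lambda_4))}.
\]
The coefficient of $t$ vanishes for at most $3|\Lambda|^2$ quadruples, and the other terms average to zero. So the upper limit in question is at most $(6/|\Lambda|)^{1/4}$.
\end{proof}

If $k$ is algebraic over a finite field, then $x_1^2+d_2x_2^2$ is defined over arbitrarily large finite subfields $\FF_r$. The non-trivial eigenvalues of its graph over $\FF_r$ are Kloosterman sums, up to sign. By the bounds of Weil and Hoffman, the chromatic number is at least $(1/2+o(1))\sqrt r$; see~\cite{Vinh}. So $\chi(\QG_Q)=\infty$ in this case too.

\subsection{The case of anisotropic forms}

From now on $Q$ is anisotropic over $F$, and $k$ is not algebraic over a finite field. Fix $1\le i<n$, and let $\pi$ be the orthogonal projection onto $P=Fe_i+Fe_{i+1}$. We identify $P$ with the field $K=F(\sqrt d)$, where $d=-d_{i+1}/d_i$, by $e_i\mapsto1$ and $e_{i+1}\mapsto\sqrt d$. Then $Q(z)=d_iz\bar z$ on $P$, and $T$ is the group of rotations of $P$, acting trivially on $P^\perp$.

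Call an ergodic measure $\omega$ on $\widehat P$ \emph{bounded} if there is $\theta\in k^\times$ such that $\theta\pi(y)$ is small for every $y\in S$. We show that bounded measures are continuous in the stable norm, and that all others decay along the sphere.

\begin{lemma}\label{lift}
If $\omega$ is bounded, then $1-\operatorname{Re}\widehat\omega(\pi v)\le C\|v\|$ for all $v\in L$, with a constant $C$ that depends on $\omega$ only through $\theta$.
\end{lemma}

\begin{proof}
Let $\zeta(v)\in(-\frac12,\frac12]$ be the representative of $\xi(\theta\pi v)$. Take $a$ from Lemma~\ref{square}. By Lemma~\ref{scalar}, $a^{-1}=g_1+\dots+g_c$ with $g_1,\dots,g_c\in G$. For $y\in S$ put
\[
\Lambda_j(y)=\sum_g\zeta(a^jgy),
\]
where $g$ runs over the $c^j$ words of length $j$ in $g_1,\dots,g_c$. Then $\Lambda_j(y)\equiv\zeta(y)\pmod1$ and $|\Lambda_j(y)|\le c^j$. By \eqref{doubly}, all terms of $\Lambda_j(y)$ have size at most $2^{-j}$ outside an event of probability $c^j2^{-2^j}$. If this holds at levels $j$ and $j+1$, and $(c+1)2^{-j}<1$, then the integer $\zeta(a^jgy)-\sum_l\zeta(a^{j+1}g_lgy)$ is zero for every word $g$. Hence $\Lambda_{j+1}(y)=\Lambda_j(y)$. So almost surely $\Lambda_j(y)$ is eventually equal to a limit $\Lambda(y)$, and $\EE|\Lambda(y)|\le C_0$ for a constant $C_0$ depending only on $c$.

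If $y_1+\dots+y_r=0$ with $y_l\in S$, then $\sum_l\zeta(a^jgy_l)$ is an integer for each word $g$. Almost surely it vanishes for all words of large length $j$. Thus $\Lambda$ extends to a random additive map $L\to\RR$ that lifts $\xi(\theta\pi v)$. We have $\EE|\Lambda(v)|\le C_0|v|_S$, and therefore $\EE|\Lambda(v)|\le C_0\|v\|$. Apply this to $\theta^{-1}v$.
\end{proof}

Fix $\varepsilon>0$. We define finitely supported probability measures $\nu_m$ on $G$, which do not depend on $i$. For $n=2$ let $\nu_m$ be the point mass at the identity. For $n\ge3$, the $k$-points of the connected group $\mathrm{SO}(Q)$ are Zariski dense and span $\mathrm M_n(k)$. So we can choose $k$-points $h_1,h_2,\dots$ inductively so that any $n^2$ of them span $\mathrm M_n(k)$. Enumerate $S=\{y_1,y_2,\dots\}$ and put $J=\lceil8n^2/\varepsilon\rceil$. Let $\nu_m$ be the law of
\[
h_{j_0}\,r_{h_{j_1}y_1}\,r_{h_{j_2}y_2}\cdots r_{h_{j_m}y_m},
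\]
where $j_0,\dots,j_m$ are independent and uniform in $\{1,\dots,J\}$.

\begin{lemma}\label{decay}
If $\omega$ is not bounded, then
\[
\limsup_{m\to\infty}\ \sup\Big\{\int|\widehat\omega(\pi\gamma gs)|\,d\nu_m(g):\ s\in S,\ \gamma\in G,\ \gamma e_i=e_i\Big\}\le2\varepsilon .
\]
\end{lemma}

\begin{proof}
Suppose not. Then for infinitely many $m$ there are $s_m$ and $\gamma_m$ such that $|\widehat\omega(\pi\gamma_mgs_m)|\ge\varepsilon$ with $\nu_m$-probability at least $\varepsilon$. Choose $\U$ to contain this set of $m$.

Since $\omega$ is not bounded, \eqref{common} shows that for every finite $\Theta\subseteq k^\times$ there is $y\in S$ such that $\theta\pi(y)$ is small for no $\theta\in\Theta$. So we can choose indices $l(m)\le m$ such that the vector $y=(y_{l(m)})\in S^\U$ satisfies $\pi(y)\notin\fa$. We will show that $\pi(y)\in\fa$. For $n=2$ this follows from Lemma~\ref{module}(a), because $T$ is transitive on $S$.

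Let $n\ge3$. For each $m$, fix all the random indices except $j_0$ and $j_{l(m)}$ so that the conditional probability is still at least $\varepsilon$. Lemma~\ref{module}(a) then gives $\gamma,g\in G^\U$ with $\gamma e_i=e_i$, and $w\in S^\U$, such that
\[
\pi(\gamma h_{j'}v_j)\in\fa,\qquad\text{where }v_j=g\,r_{h_jy}(w),
\]
for at least $\varepsilon J^2$ pairs $(j',j)$. If $z\in\fa$, then $z+\bar z\in\fa$. As $\gamma$ fixes $e_i$, the $i$-th coordinate of $h_{j'}v_j$ lies in $\fa$ for each of these pairs. At least $\varepsilon J/2\ge4n^2$ indices $j$ occur with at least $n^2$ values of $j'$; call these $j$ \emph{good}. By the spanning property, all coordinates of $v_j$ lie in $\fa$ when $j$ is good.

Let $|\cdot|$ be a valuation of $F^\U$ that is trivial on $k$, and give vectors the maximum norm. By Lemma~\ref{module}(b), applied to each coordinate of $y$, it suffices to find a good $j$ with $|v_j|\ge|y|$. Unit vectors have norm at least $1$, so we may assume that $|y|>1$.

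For non-zero vectors $x,x'$, each product of a coordinate of $x$ and a coordinate of $x'$ is a $k$-linear combination of any $n^2$ of the numbers $B(x,h_jx')$. Hence $|B(x,h_jx')|=|x||x'|$ for all but fewer than $n^2$ indices $j$. So there are good indices $j,l$ for which
\[
\alpha=B(w,h_jy),\qquad\alpha'=B(w,h_ly),\qquad\beta=B(h_jy,h_ly)
\]
satisfy $|\alpha|=|\alpha'|=|w||y|$ and $|\beta|=|y|^2$. In the identity
\[
B(v_j,v_l)=2-\alpha^2-\alpha'^2+\alpha\alpha'\beta
\]
the last term is strictly larger than the others. Therefore $|v_j||v_l|\ge|w|^2|y|^4\ge|y|^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
We prove \eqref{goal}. Call a weighting \emph{continuous along} $e_j$ if $\EE|p(xe_j)-p(0)|^2\to0$ as $\|x\|\to0$ with $x\in R$. Let $G_i$ be the pointwise stabilizer of $e_1,\dots,e_i$ in $G$. For $i=0,\dots,n-1$ we construct a weighting with $q$ colors whose correlation satisfies
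\begin{equation}\label{induction}
\limsup_{m\to\infty}\ \sup_{s\in S,\ \gamma\in G_i}\int\psi(\gamma gs)\,d\nu_m(g)\le2i\varepsilon,
\end{equation}
and which, if $i\ge1$, is continuous along $e_1,\dots,e_{i+1}$. For $i=0$ the given coloring provides one.

Suppose that the weighting for $i-1$ has been constructed, and let $P$ and $T$ be as above. Since $T\subseteq G_{i-1}$, averaging over $T$ preserves \eqref{induction} for $i-1$. It also preserves continuity along $e_1,\dots,e_{i-1}$. So we may assume that the weighting is $T$-invariant.

Let $\tau_v$ denote the translation operators on its $L^2$ space. Let $\mathcal H$ consist of those $f$ for which $\|\tau_vf-f\|_2\to0$ as $\|v\|\to0$ with $v\in L\cap P$. This closed subspace contains the constants and is stable under complex conjugation and absolute values. It is therefore the $L^2$ space of a $\sigma$-algebra, which is invariant under $T$ and under all translations. The conditional expectation $p'$ of $p$ on this $\sigma$-algebra is again a weighting, and it is continuous along $e_1,\dots,e_{i+1}$.

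Put $f_c=p_c(0)-p'_c(0)\in\mathcal H^\perp$. The correlations of $p$ and $p'$ satisfy $\psi=\psi'+\widehat\mu$, where $\mu$ is the sum of the spectral measures of the $f_c$ on $\widehat V$. This measure is $T$-invariant and has mass at most $1$. Each of its ergodic components is the product of an ergodic measure $\omega$ on $\widehat P$ and a point mass on $\widehat{P^\perp}$.

We claim that almost no $\omega$ is bounded. For $\theta\in k^\times$, let $Z\subseteq\widehat V$ be the invariant Borel set of points whose component is bounded with this $\theta$. The spectral projections of the $f_c$ to $Z$ lie in $\mathcal H^\perp$. By Lemma~\ref{lift} they also lie in $\mathcal H$. So $\mu(Z)=0$, and the claim follows because $k$ is countable. Now $|\widehat\mu(v)|$ is at most the integral of $|\widehat\omega(\pi v)|$ over the components. Lemma~\ref{decay} and Fatou's lemma give \eqref{induction} for $\psi'$ and $i$. This completes the induction.

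We end with a weighting $p$ that is continuous along every $e_j$, and a finitely supported probability measure $\nu=\nu_m$, such that
\begin{equation}\label{final}
\int\psi(gs)\,d\nu(g)\le2n\varepsilon\qquad\text{for all }s\in S .
\end{equation}
If the stable norm vanished identically, continuity would give $p(v)=p(0)$ for all $v\in L$. Then $\psi\ge1/q$ on $S$, which contradicts \eqref{final} for small $\varepsilon$. So Lemma~\ref{banach} applies, and part (a) gives the ordering.

Finally, let $X\subseteq\RR^n$ be a finite set with $r$ pairs at distance one. Carry out the construction with $3nr\varepsilon<1$, and take $\phi$ from Lemma~\ref{banach}(b). The finitely many $g$ in the support of $\nu$ have entries in $R$. So if $\eta$ is small enough, continuity and \eqref{final} give
\[
\int\psi\big(g\phi(x)-g\phi(x')\big)\,d\nu(g)\le3n\varepsilon
\]
for each of the $r$ pairs. Sample $g$ and $p$, and then color the points $x\in X$ independently according to the probability vectors $p(g\phi(x))$. The expected number of monochromatic pairs at distance one is at most $3nr\varepsilon<1$. So $X$ is $q$-colorable, and $\chi(\RR^n)\le q$ by the de Bruijn-Erd\H os theorem.
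\end{proof}

%=====================================
\section{Application to the $p$-adic Hadwiger-Nelson problem}\label{application}

For $p\equiv3\pmod4$ the unit-distance graph of $\QQ_p^2$ is disconnected, so Theorem~\ref{general} does not apply to it directly. It does apply to an ultraproduct of these graphs.

\begin{proof}[Proof of Theorem~\ref{app}]
For $p/2+O(1)$ residues $x\in\FF_p$, the element $4-x^2$ is a non-zero square. If $p$ is large, then by the Cauchy-Davenport theorem every residue is a sum of three of these. By Hensel's lemma, every element of $\ZZ_p$ is a sum of three numbers $x$ for which $4-x^2=y^2$ has a solution $y\in\ZZ_p$. For such $x$, the vector $(x,0)$ is the sum of the two unit vectors $(x/2,\pm y/2)$. Hence every point of $\ZZ_p^2$ is a sum of twelve unit vectors.

Suppose that $\chi(\QQ_p^2)\le q$ for infinitely many primes $p$, and let $F$ be a non-principal ultraproduct of these fields. The ultraproduct of the colorings shows that $\chi(F^2)\le q$. A rational point lies in $\ZZ_p^2$ for all but finitely many $p$. So $\QQ^2$ lies in the component of $0$ in $F^2$. On the other hand, $-1$ is a sum of two squares in $\QQ_p$ for odd $p$, and hence also in $F$. So $F$ has no ordering. Theorem~\ref{general} with $k=\QQ$ gives $\chi(F^2)=\infty$, a contradiction.
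\end{proof}

%=====================================
\end{document}
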